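\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[A hoop theorem without symmetry]{A hoop theorem without symmetry and horizon detection with total matter mass}
\author{Claude}
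\date{Autonomous unpublished manuscript}

\begin{abstract}
For compact, simply connected initial data sets with untrapped boundary that satisfy the dominant energy condition, we prove that a body whose total matter mass exceeds a universal multiple of its size $L$ lies inside a single spherical apparent horizon, apart from mass at most $L/2$. No symmetry, slicing condition or pointwise lower bound for the density is assumed. The size is the reciprocal Cheeger constant of the mass distribution, and for convex bodies it is controlled by the circumference. This establishes a form of the trapped surface conjecture of Seifert and the hoop conjecture of Thorne. The proof rests on a scale-invariant separator theorem for three-spheres of nonnegative scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

An initial data set for the Einstein equations is a Riemannian $3$-manifold $(\Omega,g)$ with a symmetric $2$-tensor $k$. The energy and momentum densities of matter are given by
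\[
16\pi\mu=R_g+(\Tr_gk)^2-|k|_g^2,\qquad 8\pi J=\Div_g\big(k-(\Tr_gk)g\big),
\]
and the dominant energy condition says that
\[
\rho:=\mu-|J|_g\geq0 .
\]
Under this condition the ADM mass is nonnegative \cite{SY2}, and mass and horizons are expected to be related in two directions. The Penrose inequality says that a horizon forces mass. It was proved for $k=0$ by Huisken--Ilmanen \cite{HI} and Bray \cite{Bray}, and for general $k$ with a non-sharp constant by Allen--Bryden--Kazaras--Khuri \cite{ABKK}. A proof of the sharp inequality is given in the recent preprint \cite{OA}.

This paper concerns the opposite direction, that concentrated mass forces a horizon. The hoop conjecture of Thorne \cite{Th} and the trapped surface conjecture of Seifert \cite{Se} ask for a universal constant $a$ such that a horizon is present whenever some body $B$ satisfies
\begin{equation}\label{conj}
\operatorname{Mass}(B)\geq a\cdot\operatorname{Size}(B).
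\end{equation}
Finding suitable notions of mass and size is part of the problem.

In spherical symmetry such statements were proved by Bizo\'n--Malec--\'O Murchadha \cite{BMO} and Khuri \cite{Kh}, among others. Malec \cite{Ma} and Malec--Xie \cite{MX} treat special non-spherical geometries. The closest earlier statement to ours is that of Khuri--Xie \cite{KX}, who use the mass $\int_B\rho$ for axisymmetric bodies that avoid the axis. Without symmetry, the basic result is due to Schoen--Yau \cite{SY3}, with extensions by Yau \cite{Y} and Hirsch--Kazaras--Khuri--Zhang \cite{HKKZ}. These theorems compare the \emph{minimum} of $\rho$ over a region with a radius or width of the region, and so they do not see the total mass. For a uniform disc of radius $r$ and thickness $h\ll r$, for instance, the Schoen--Yau criterion asks for mass of order $r^2/h$, whereas the conjecture predicts order $r$.

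Shi--Tam \cite{ST} used quasi-local mass to detect minimal surfaces when $k=0$. Alaee--Lesourd--Yau \cite{ALY}, whose paper is our starting point, single out the problem of replacing the pointwise hypothesis of \cite{SY3} by a quasi-local one for general $k$. Their criterion is phrased through Hawking masses in a Jang graph, and it requires an additional condition on the solution of Jang's equation.

Here we prove \eqref{conj} with hypotheses on $(g,k)$ alone. We keep the first three conditions in the definition of admissibility in \cite{ALY} and drop the fourth.

\begin{defn}
A smooth initial data set $(\Omega,g,k)$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] $\Omega$ is compact and simply connected, with nonempty connected boundary;
\item[(ii)] the outward mean curvature of the boundary satisfies $H>|\Tr_{\partial\Omega}k|$;
\item[(iii)] $\rho\geq0$.
\end{itemize}
\end{defn}

A large coordinate ball in a simply connected, complete, one-ended asymptotically flat data set with $\rho\geq 0$ is admissible. Every closed connected surface $\Sigma$ embedded in the interior of $\Omega$ \emph{encloses} a compact region $D$ disjoint from $\partial\Omega$. We call $\Sigma$ an \emph{apparent horizon} if $H_\Sigma+\Tr_\Sigma k\equiv0$ or $H_\Sigma-\Tr_\Sigma k\equiv0$ for the normal pointing out of $D$. A \emph{cut} is a smooth compact properly embedded surface $S$, possibly disconnected, that divides $\Omega$ into two parts $\Omega_1,\Omega_2$.

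\begin{defn}
The \emph{mass} of a Borel set $B\subset\Omega$ is $M(B)=\int_B\rho\,dV$. A \emph{body} is an open set of positive mass. Its \emph{size} $L(B)\in(0,\infty]$ is the least $L$ such that
\[
\min\{M(B\cap\Omega_1),M(B\cap\Omega_2)\}\leq L\int_{S\cap B}\rho\,dA\qquad\text{for every cut }S.
\]
\end{defn}

The size is a length, and it does not change when $\rho$ is multiplied by a constant. For uniform density it is the reciprocal of the Cheeger constant of $B$. In that case it is at most a constant times the diameter for Euclidean convex bodies, spherical shells and cubical lattices of rods, however thin these are.

\begin{thm}\label{main}
There is a universal constant $a$ with the following property. Let $\Omega$ be admissible and let $B\subset\Omega$ be a body with
\[
M(B)\geq a\,L(B).
\]
Then $\Omega$ contains an apparent horizon diffeomorphic to $S^2$, and the region $D$ that it encloses satisfies
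\[
M(B\setminus D)\leq\tfrac12L(B).
\]
\end{thm}

The theorem thus locates the horizon as well as detecting it. To recover Thorne's circumference, call $B$ \emph{$\Lambda$-convex} if there are a bounded open convex set $B_0\subset\R^3$, a log-concave function $\rho_0$ on $B_0$, and a $\Lambda$-bi-Lipschitz diffeomorphism $\Phi:B_0\to B$ (for the intrinsic metrics) with $\Lambda^{-1}\rho_0\leq\rho\circ\Phi\leq\Lambda\rho_0$. Let $\mathcal C(B)$ be the supremum of the lengths of the hoops $\Phi(\Gamma)$, where $\Gamma\subset B_0$ is a closed convex plane curve.

\begin{cor}\label{hoop}
Let $\Omega$ be admissible and let $B$ be a $\Lambda$-convex body. Then $L(B)\leq\Lambda^8\mathcal C(B)$. In particular, the conclusion of Theorem \ref{main} holds if $M(B)\geq a\Lambda^8\mathcal C(B)$.
\end{cor}

The constant does not depend on the shape of $B_0$, so arbitrarily thin pancakes and spindles are covered. Our proof gives no useful numerical value for $a$. If the body has a good parametrization, and we ask only for existence, then a simpler argument based on Llarull's theorem gives an explicit constant.

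\begin{prop}\label{explicit}
Let $\Omega$ be admissible. Let $\Phi$ be a diffeomorphism from the open unit ball onto a body $B$, which carries normalized Lebesgue measure to $\rho\,dV/M(B)$ and satisfies $|d\Phi|\leq r$ in operator norm. If $M(B)>2r$, then $\Omega$ contains an apparent horizon.
\end{prop}

For a Euclidean ellipsoid of uniform density this condition reads $M(B)>\diam B$. In the non-existence direction, Corollary \ref{hoop} is optimal up to the constant for every convex shape, and for general bodies $L$ cannot be replaced by the diameter.

\begin{prop}\label{sharp}
\begin{itemize}
\item[(i)] Let $B_0\subset\R^3$ be bounded, open and convex, and let $0<m\leq10^{-3}\diam B_0$. Then some admissible data set without apparent horizons contains a $2$-convex body of mass $m$, modelled on $B_0$ with constant $\rho_0$.
\item[(ii)] There are admissible data sets without apparent horizons that contain bodies $B$, diffeomorphic to a ball, for which the ratio of $M(B)$ to the intrinsic diameter of $B$ is arbitrarily large.
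\end{itemize}
\end{prop}

The hypothesis of Theorem \ref{main} is easily realized. On the Euclidean unit ball, $k=-g/h$ has $8\pi\rho=(3-2|\nabla h|)/h^2$. We can choose $h$ to be any small positive constant on $\{|x|<1/4\}$, with $|\nabla h|\leq3/2$ everywhere and $h>1$ on the boundary. So every Euclidean shape occurs with arbitrarily large uniform density. The theorem does share two limitations with \cite{SY3}. First, only matter contributes to $M$. Second, the horizon comes from blow-up of Jang's equation. When $k=0$ there is no blow-up, and the proof shows instead that $M(B)<aL(B)$ for every body.

The main ingredient is the following Riemannian theorem.

\begin{thm}\label{sep}
There is a universal constant $C_0$ with the following property. Let $N$ be a closed simply connected Riemannian $3$-manifold with scalar curvature $R\geq0$, and let $\nu$ be an absolutely continuous probability measure on $N$. Then there is a Lipschitz function $\psi:N\to[0,1]$ with
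\[
\nu(\psi=0)\geq\tfrac15,\qquad\nu(\psi=1)\geq\tfrac15,\qquad\int_N\big(R|\nabla\psi|+|\nabla\psi|^3\big)\,dV\leq C_0 .
\]
\end{thm}

By the coarea formula, every such $\nu$ can be divided into comparable parts by a surface on which $\int R\,dA$ is universally bounded. This may be compared with the waist inequality of Liokumovich--Maximo \cite{LM}, which bounds areas under a uniform positive lower bound on $R$.

The term $\int|\nabla\psi|^3$ is conformally invariant. Taking $\nu$ to be the normalized volume of a conformal metric and using $\psi$ as a test function, we also obtain an analogue of Hersch's inequality \cite{He}: every metric on $S^3$ that is conformal to one with $R\geq0$ satisfies
\[
\lambda_1\Vol^{2/3}\leq10\,C_0^{2/3}.
\]
Without the conformal hypothesis no such bound holds \cite{CD}.

We prove Theorem \ref{sep} with $3$-harmonic functions. If it failed, then $\nu$ would act as a perfect conductor, and two potentials generated inside the conductor would agree outside it while being unrelated just inside. Nonnegative scalar curvature forbids such an abrupt change. Curvature enters only through Lemma \ref{stern}, which is a version of Stern's level set inequality \cite{St}. Related $p$-harmonic formulas appear in \cite{AMMO,HMT}, and the case $p=3$ is used in \cite{MY}. We also use Moser's logarithmic estimate \cite{Mo}. The passage to initial data combines the Jang reduction of Schoen--Yau \cite{SY2,SY3}, a path of metrics used by Mantoulidis--Schoen \cite{MS}, and a smoothing of corners in the manner of Miao \cite{Mi}.

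\section{Definitions and Preliminaries}

The letter $C$ denotes universal constants, $\norm{\cdot}_p$ is the $L^p$ norm, and $u\wedge v=\min\{u,v\}$. We first collect the facts about Jang's equation that we need.

\begin{prop}\label{jang}
Let $\Omega$ be admissible. There is a finite, possibly empty, family of apparent horizons $\Sigma_i$ enclosing disjoint regions $D_i$, and a smooth solution $f$ of Jang's equation on $G=\Omega\setminus\bigcup D_i$ with $f=0$ on $\partial\Omega$, such that the following hold for $\bar g=g+df^2$.
\begin{itemize}
\item[(i)] There is a vector field $X$ with $\bar R\geq16\pi\rho+2|X|_{\bar g}^2-2\Div_{\bar g}X$ on $G$ and $\bar H\geq\bar g(X,\bar n)$ on $\partial\Omega$, where $\bar n$ is the outward unit normal.
\item[(ii)] The graph of $f$ is smoothly asymptotic to the vertical cylinders over the $\Sigma_i$. Thus $G$ has ends $\Sigma_i\times[0,\infty)$ on which $\bar g-(dt^2+\gamma_i)\to0$ with all derivatives as $t\to\infty$. Here $\gamma_i$ is the metric of $\Sigma_i$.
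\item[(iii)] Suppose that admissible data $(g_j,k_j)$ converge smoothly to $(g,k)$, and let $\Sigma^j$ be one of the horizons so obtained for $(g_j,k_j)$. Then a subsequence of $\Sigma^j$ converges smoothly, with multiplicity one, to an apparent horizon of $(g,k)$.
\end{itemize}
\end{prop}

Existence, (ii) and the first inequality in (i) are due to Schoen--Yau \cite{SY2,SY3}; see also \cite[Section 3]{AEM}. The boundary inequality is in \cite{Y} and \cite[Section 4]{LY}. For (iii), the $\Sigma^j$ avoid a fixed collar of $\partial\Omega$ by the maximum principle. They are components of almost minimizing boundaries, with a constant depending only on $\sup|k_j|$, so the compactness and regularity theorems of Eichmair \cite[Appendix A]{Ei} apply; see again \cite{AEM}.

Integrating (i) by parts gives, for compactly supported $\phi$ that need not vanish on $\partial\Omega$,
\begin{equation}\label{form}
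\int_G\Big(2|\nabla\phi|_{\bar g}^2+(\bar R-16\pi\rho)\phi^2\Big)dV_{\bar g}+2\int_{\partial\Omega}\bar H\phi^2\,dA\geq0 .
\end{equation}

Next we recall conformal capacity on a closed connected Riemannian $3$-manifold $N$. Let $\mathcal W=C^0(N)\cap W^{1,3}(N)$. A \emph{plate} is a compact connected set with nonempty interior.

\begin{defn}
The \emph{capacity} and the \emph{modulus} of two disjoint plates $P,Q$ are
\[
\Cp(P,Q)=\inf\Big\{\int_N|\nabla f|^3:\ f\in\mathcal W,\ f|_P=1,\ f|_Q=0\Big\},\qquad T(P,Q)=\Cp(P,Q)^{-1/2}.
\]
The \emph{potential} $u$ of $(P,Q)$ is $T(P,Q)$ times the minimizer. We write
\[
F_u=|\nabla u|\nabla u,\qquad de_u=|\nabla u|^3dV.
\]
\end{defn}

The capacity is positive and is subadditive in $P$. It tends to zero when one plate is a ball shrinking to a point. The minimizer exists, is unique, and takes values in $[0,1]$. It is continuous because, for the exponent equal to the dimension, every point of a nondegenerate continuum satisfies Wiener's criterion \cite[Chapter 6]{HKM}. It is $C^1$ away from the plates \cite{To}.

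With our normalization $e_u(N)=T:=T(P,Q)$, and the Euler--Lagrange equation reads
\begin{equation}\label{EL}
\int_N\ip{F_u}{\nabla\xi}=\xi|_P-\xi|_Q\qquad\text{for $\xi\in\mathcal W$ constant on each plate.}
\end{equation}
Testing with truncations of $u$ gives
\begin{equation}\label{slab}
e_u(s\leq u\leq t)=t-s,\qquad0\leq s\leq t\leq T.
\end{equation}

Let $0\leq s<t<T$. The set $\{u>t\}$ is connected, as one sees by testing with $(u-t)\mathbf 1_U$ for a component $U$ that misses $P$. Taking nested intersections of closures shows that $\{u\geq t\}$ is a plate, and in the same way so is $\{u\leq s\}$. By \eqref{EL}, \eqref{slab} and H\"older's inequality, this pair of plates has modulus $t-s$ and potential $(u\wedge t-s)_+$. Likewise $T(\{u\geq t\},Q)=t$.

Finally, we use the following inequality for vectors \cite[Lemma 4.2]{Lin}:
\begin{equation}\label{convex}
\tfrac13|q-p|^3\leq|q|^3+2|p|^3-3|p|\ip pq .
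\end{equation}

\section{Proof of Main Results}

We begin with three lemmas on potentials. The first shows that their level sets carry bounded scalar curvature on average, and that their gradients vary in a controlled way.

\begin{lem}\label{stern}
Let $N$ be simply connected with $R\geq0$. Let $u$ be a potential of modulus $T$, and let $\varphi\in C_c^\infty(0,T)$. Then $A_u=\varphi(u)|\nabla u|^{1/2}$ belongs to $W^{1,2}(N)$, and
\[
\int_N\big(|\nabla A_u|^2+RA_u^2\big)\,dV\leq\int_0^T\big(8\pi\varphi^2+34\varphi'^2\big)\,dt .
\]
\end{lem}

\begin{proof}
Enlarge the plates $P,Q$ slightly to smooth connected domains. For $\tau>0$, let $f$ minimize $\int(|\nabla f|^2+\tau^2)^{3/2}$ with the values $T$ and $0$ on these domains. Then $f$ is continuous, and it is smooth away from the two domains. For $0<t<T$, the sets $\{f>t\}$ and $\{f<t\}$ are connected by the maximum principle. Hence each regular level set is connected, since otherwise some loop would cross one of its components exactly once. Its Gauss curvature therefore satisfies $\int K\leq4\pi$.

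Put $s=|\nabla f|$. Where $s>0$, let $n=\nabla f/s$ and $s_n=\ip{\nabla s}n$. Let $H$, $\mathrm{II}$ and $\nabla^\top$ be the mean curvature, second fundamental form and gradient of the level sets. The equation $\Div(\sqrt{s^2+\tau^2}\,\nabla f)=0$ says that
\[
sH=-\beta s_n,\qquad\beta=1+\frac{s^2}{s^2+\tau^2}\in[1,2].
\]
Consider the vector field
\[
Y=s^{-1}\big(\Delta f\,\nabla f-\nabla^2f(\nabla f)\big)=sHn-\nabla^\top s.
\]
It satisfies $\ip Y{\nabla s}\leq0$ and $|\ip Y{\nabla f}|\leq2s|\nabla s|$. By Bochner's formula,
\[
\Div Y=s\big(H^2-|\mathrm{II}|^2-\Ric(n,n)\big)-\frac{\beta s_n^2+|\nabla^\top s|^2}{s}.
\]
Now use $|\mathrm{II}|^2\geq H^2/2$, the Gauss equation $2\Ric(n,n)=R-2K+H^2-|\mathrm{II}|^2$, and the bounds $\beta^2/2\leq\beta$ and $2\beta-\beta^2/2\geq3/2$. We obtain the two inequalities
\begin{equation}\label{divY}
\Div Y\leq-s\Ric(n,n),\qquad2\Div Y+sR+\frac{3|\nabla s|^2}{2s}\leq2Ks .
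\end{equation}

To deal with critical points, consider the smooth fields $Y_\delta=s(s^2+\delta^2)^{-1/2}Y$. On $\{s=0\}$ we have $\nabla^2f=0$ almost everywhere, so $\Div Y_\delta=0$ almost everywhere there. On $\{s>0\}$ we have $\Div Y_\delta\to\Div Y$ as $\delta\to0$. Moreover $\Div Y_\delta\leq s|\Ric|$, by \eqref{divY} and $\ip Y{\nabla s}\leq0$. Write $\varphi$ for $\varphi(f)$. Integration by parts and Fatou's lemma show that $\varphi^2\Div Y$ is integrable on $\{s>0\}$, with
\[
\int_{\{s>0\}}\varphi^2\Div Y\geq-4\int|\varphi\varphi'|\,s|\nabla s| .
\]
Multiply the second inequality in \eqref{divY} by $\varphi^2$ and integrate, using the coarea formula and Sard's theorem. Since $8|\varphi\varphi'|s|\nabla s|\leq\varphi^2|\nabla s|^2/(2s)+32\varphi'^2s^3$, the result is
\[
\int_{\{s>0\}}\varphi^2\Big(sR+\frac{|\nabla s|^2}s\Big)\leq8\pi\int_0^T\varphi^2dt+32\int\varphi'(f)^2s^3 .
\]
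Approximating $\sqrt s$ by $\sqrt{s+\delta}$, we find that $A_f=\varphi(f)\sqrt s$ lies in $W^{1,2}$ and
\begin{equation}\label{Af}
\int\big(|\nabla A_f|^2+RA_f^2\big)\leq8\pi\int_0^T\varphi^2dt+34\int\varphi'(f)^2|\nabla f|^3 .
\end{equation}

Now let the two domains shrink to $P,Q$ and let $\tau\to0$. Rescaled truncations of $u$ are constant near the plates, so they are eventually competitors. Hence $\limsup\int|\nabla f|^3\leq T$. Since $\int\ip{F_u}{\nabla f}=T$ and $f=u$ on $Q$, inequality \eqref{convex} shows that $f\to u$ in $W^{1,3}$. Thus $A_f\to A_u$ in $L^2$. The lemma follows from \eqref{Af}, lower semicontinuity and \eqref{slab}.
\end{proof}

The second lemma needs no curvature assumption. It says that a subset of nearly full capacity acts as a Faraday cage.

\begin{lem}\label{cage}
There is a universal function $\omega$, with $\omega(\eps)\to0$ as $\eps\to0$, for which the following holds. Let $w$ be the potential of $(E,Q)$, where $T(E,Q)=1$. Let $P\subset E$ be a plate with $3\leq T(P,Q)\leq4$ and potential $u$. Suppose that $u\leq1+\eps$ on a plate $E'\subset E$ with $T(E',Q)\leq1+\eps$. Then
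\[
\norm{\nabla(u\wedge1-w)}_3\leq\omega(\eps).
\]
\end{lem}

\begin{proof}
Let $\xi\in\mathcal W$ vanish on $E'\cup Q$, with $\norm{\nabla\xi}_3=1$. Then $w-t\xi$ is a competitor for $\Cp(E',Q)$. So for $0<t\leq1$,
\[
1-2\eps\leq\int|\nabla(w-t\xi)|^3\leq1-3t\int\ip{F_w}{\nabla\xi}+Ct^2 .
\]
Taking $t=\sqrt\eps$ and rescaling $\xi$, we get
\begin{equation}\label{almost}
\int\ip{F_w}{\nabla\xi}\leq C\sqrt\eps\,\norm{\nabla\xi}_3\qquad\text{whenever }\xi|_{E'\cup Q}=0 .
\end{equation}

Put $z=(u-1-\eps)_+$, and for $\lambda\geq1$ put $S_\lambda=\{z>\lambda(1-w)\}$. These sets decrease with $\lambda$. Applying \eqref{almost} to $\xi=(z-\lambda(1-w))_+$ gives $\lambda e_w(S_\lambda)\leq Ce_w(S_\lambda)^{2/3}+C\lambda\sqrt\eps$. Hence
\begin{equation}\label{weak}
e_w(S_\lambda)\leq C(\lambda^{-3}+\sqrt\eps).
\end{equation}

Fix an integer $m\geq2$ and suppose that $\sqrt\eps\leq m^{-3(m+1)}$. Since $e_u(N)\leq4$, there is $\lambda\in\{m,m^2,\dots,m^m\}$ with $e_u(S_\lambda\setminus S_{m\lambda})\leq4/m$. The function $z\wedge\lambda(1-w)$ vanishes on $P\cup Q$. By \eqref{EL}, H\"older's inequality and \eqref{weak},
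\begin{align*}
e_u(\{z>0\}\setminus S_\lambda)&=\lambda\int_{S_\lambda}\ip{F_u}{\nabla w}\\
&\leq\lambda\Big((4/m)^{2/3}e_w(S_\lambda)^{1/3}+4^{2/3}e_w(S_{m\lambda})^{1/3}\Big)\leq Cm^{-2/3}.
\end{align*}
Splitting $\{z>0\}$ into $S_\lambda$ and the remainder, we deduce
\[
\int_{\{z>0\}}\ip{F_u}{\nabla w}\leq C\lambda^{-1}+Cm^{-4/9}\leq Cm^{-4/9}.
\]
The same integral over all of $N$ equals $1$, by \eqref{EL}. So $\tilde u=u\wedge(1+\eps)$ satisfies $\int|\nabla\tilde u|\ip{\nabla\tilde u}{\nabla w}\geq1-Cm^{-4/9}$, and \eqref{convex} gives
\[
\tfrac13\norm{\nabla(\tilde u-w)}_3^3\leq2\eps+Cm^{-4/9}.
\]
Finally $\norm{\nabla(\tilde u-u\wedge1)}_3^3=\eps$, and we may let $m\to\infty$ as $\eps\to0$.
\end{proof}

The third lemma shows that, when $R\geq0$, two potentials which agree below a level cannot separate immediately above it.

\begin{lem}\label{branch}
There is a universal $\sigma>0$ with the following property. Let $N$ be simply connected with $R\geq0$. Let $u,v$ be the potentials of $(P,Q)$ and $(P',Q)$, both with modulus in $[3,4]$. Then the following cannot both hold:
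\[
u\leq1+\sigma\ \text{ on }P',\qquad\norm{\nabla(u\wedge1-v\wedge1)}_3\leq\sigma^2 .
\]
\end{lem}

\begin{proof}
Suppose that both hold, and fix $\delta\in(0,1/4)$. We write $o(1)$ for a quantity bounded by a function of $\sigma$ and $\delta$ alone that tends to zero with $\sigma$. Define
\[
\chi=\Big(1-\sigma^{-1}(v\wedge1-u\wedge1)_+\Big)_+ .
\]
Then $\chi=1$ on $Q$ and $\norm{\nabla\chi}_3\leq\sigma$, and $u\wedge1>v\wedge1-\sigma$ wherever $\chi>0$. Testing the equation for $v$ with $(T(P',Q)-v)(1-\chi)$ gives
\begin{equation}\label{chi}
\int(1-\chi)\,de_v\leq C\sigma .
\end{equation}

\emph{Step 1: above the level $v=1+\delta$, the function $u$ is nearly constant.} Let
\[
\chi_1=\chi\cdot\big(1\wedge\delta^{-1}(v-1)_+\big),\qquad y=\max\{u-1+2\sigma,\sigma\}.
\]
Then $\norm{\nabla\chi_1}_3\leq2/\delta$. Where $\chi_1>0$ we have $u>1-\sigma$, so that $y=u-1+2\sigma$. The function $\chi_1^3(y^{-2}-1)_+$ vanishes on $P\cup Q$. Testing the equation for $u$ with it gives
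\[
2\int_{\{y<1\}}\chi_1^3|\nabla\log y|^3\leq3\int_{\{y<1\}}\chi_1^2|\nabla\log y|^2|\nabla\chi_1| .
\]
Hence the $L^3$ norm of $\chi_1\nabla\log y$ on $\{y<1\}$ is at most $3/\delta$.

Let $\theta$ equal $0$ where $y\leq3\sigma$, equal $1$ where $y\geq\sqrt\sigma$, and be affine in $\log y$ in between. Then $\theta=0$ on $P'$. The $L^3$ norm of $\nabla(\chi\theta)$ on $\{v>1+\delta\}$ is at most $\sigma+C/(\delta|\log\sigma|)=o(1)$. Testing the equation for $v$ with $(v-1-\delta)_+\chi\theta$ therefore gives
\[
\int_{\{v>1+\delta\}}\chi\theta\,de_v=o(1).
\]
A point at which $v>1+\delta$, $\chi>1/2$ and $\theta<1$ lies in $Z=\{|u-1|<\sqrt\sigma\}$. Together with \eqref{chi} and \eqref{slab}, this shows that
\begin{equation}\label{private}
e_v(\{v>1+\delta\}\setminus Z)=o(1),\qquad e_u(Z)=2\sqrt\sigma .
\end{equation}

\emph{Step 2: the ratio of the gradients drops from $1$ to $0$.} Fix $\varphi\in C_c^\infty(0,3)$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[1/2,2]$. Let $A_u,A_v$ be as in Lemma \ref{stern}. The function $\eta=1\wedge(A_u/A_v)$ is defined $e_v$-almost everywhere on $\{1/2\leq v\leq2\}$. By \eqref{private} and H\"older's inequality,
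\begin{equation}\label{upper}
\int_{\{1+\delta<v<1+2\delta\}}\eta\,de_v\leq o(1)+\int_Z|\nabla u|^{1/2}|\nabla v|^{5/2}=o(1).
\end{equation}

On $\{1-\delta<v<1\}$, outside a set of $e_v$-measure at most $C\sigma+\sigma^3$, we have both $\chi>0$ and $|\nabla(u\wedge1)-\nabla v|<\sigma|\nabla v|$. At almost all such points $1/2<u<1$ and $\eta\geq\sqrt{1-\sigma}$. Thus
\begin{equation}\label{lower}
\int_{\{1-\delta<v<1\}}\eta\,de_v\geq\delta-o(1).
\end{equation}

\emph{Step 3: the drop is too fast.} Let $h$ be the piecewise linear function, supported in $[1-\delta,1+2\delta]$, that rises to $1$ on $[1-\delta,1]$, equals $1$ on $[1,1+\delta]$, and falls to $0$ on $[1+\delta,1+2\delta]$. For $\tau>0$, the function $\eta_\tau=1\wedge\frac{A_u}{A_v+\tau}$ lies in $W^{1,2}$, and
\[
|\nabla\eta_\tau|\leq\frac{|\nabla A_u|+|\nabla A_v|}{A_v+\tau}.
\]
Near the support of $h(v)$, the field $F_v$ is bounded and divergence free, and $|F_v|=A_v^4$. We may therefore test the equation for $v$ with $h(v)\eta_\tau$. Letting $\tau\to0$, we obtain
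\[
\int h'(v)\,\eta\,de_v\leq\int_{\{1-\delta<v<1+2\delta\}}A_v^3\big(|\nabla A_u|+|\nabla A_v|\big)\leq C\sqrt\delta .
\]
The last step uses the Cauchy--Schwarz inequality, the identity $A_v^6=|\nabla v|^3$ on this set, \eqref{slab} and Lemma \ref{stern}. By \eqref{upper} and \eqref{lower}, the left side is at least $1-o(1)$. Choosing first $\delta$ and then $\sigma$ small gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sep}]
Fix a universal $\eps\in(0,1/100)$ with $6\eps\leq\sigma$ and $2\omega(6\eps)\leq\sigma^2$. Write
\[
\mathcal E(\psi)=\int\big(R|\nabla\psi|+|\nabla\psi|^3\big),\qquad r_t(x)=1\wedge\eps^{-1}(x-t)_+ .
\]
Let $u$ be any potential of modulus $T$, and let $\eps\leq t\leq T-2\eps$. Then $r_t(u)$ is Lipschitz. Apply Lemma \ref{stern} with $\varphi=1$ on $[t,t+\eps]$ and $\varphi$ supported in $(t-\eps,t+2\eps)$. With \eqref{slab}, this gives $\mathcal E(r_t(u))\leq C_1\eps^{-2}$ for a universal $C_1$.

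Set $C_0=2C_1\eps^{-2}$ and suppose that the theorem fails. Then every Lipschitz function $\psi:N\to[0,1]$ satisfies
\begin{equation}\label{H}
\mathcal E(\psi)\leq C_0\quad\Longrightarrow\quad\nu(\psi=0)<\tfrac15\ \text{ or }\ \nu(\psi=1)<\tfrac15 .
\end{equation}
Call a set \emph{heavy} if its $\nu$-measure exceeds $1/2$.

\emph{Step 1: a heavy plate of nearly least capacity.} The complement of a small open ball is a heavy plate. Choose a concentric closed ball $Q_0$ so small that the pair has modulus at least $3$. Let $T_*\geq3$ be the supremum of $T(E_0,Q_0)$ over heavy plates $E_0$ disjoint from $Q_0$. It is finite. Indeed, heavy sets have volume bounded below because $\nu$ is absolutely continuous, and functions vanishing on $Q_0$ satisfy a Poincar\'e inequality.

Choose $E_0$ with modulus $T_0>T_*-\eps$, let $w_0$ be its potential, and put
\[
t_0=T_0-3\eps,\qquad E=\{w_0\geq t_0\},\qquad Q=\{w_0\leq t_0-1\}.
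\]
Then $T(E,Q)=1$. Let $w$ be the potential of $(E,Q)$. We claim that
\begin{equation}\label{extremal}
T(E',Q)<1+4\eps\qquad\text{for every heavy plate $E'$ disjoint from $Q$.}
\end{equation}
Let $w'$ be the potential of $(E',Q)$, and put $T'=t_0-1+T(E',Q)$. The function $w_0\wedge(t_0-1)+w'$ vanishes on $Q_0$, equals $T'$ on $E'$, and has energy $T'$. So $T'\leq T(E',Q_0)<T_0+\eps$, which is \eqref{extremal}.

\emph{Step 2: every heavy connected open set $U\subset E$ contains a heavy plate, and also a plate $P$ with $3\leq T(P,Q)\leq4$.} Take a heavy compact connected subset of $U$. Cover it by finitely many closed balls in $U$ centred on it, each of capacity at most $\frac19-\frac1{16}$ relative to $Q$. Their union is a heavy plate, and by \eqref{extremal} its capacity exceeds $\frac19$. Order the balls so that the partial unions are connected. By subadditivity, one partial union has capacity in $[\frac1{16},\frac19]$.

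\emph{Step 3: if $P\subset E$ is a plate with $3\leq T(P,Q)\leq4$ and potential $u$, then $E\cap\{u<1+6\eps\}$ contains a heavy connected open set $U_u$.} The function $r_{t_0+\eps}(w_0)$ equals $1$ on $E_0$, so \eqref{H} gives $\nu(w_0\leq t_0+\eps)<1/5$. The plate $\{u\geq1+4\eps\}$ has modulus $1+4\eps$, so by \eqref{extremal} it is not heavy. Applying \eqref{H} to $r_{1+4\eps}(u)$ then gives $\nu(u\geq1+5\eps)<1/5$. Hence the function
\[
\psi=r_{t_0}(w_0)\wedge\big(1-r_{1+5\eps}(u)\big)
\]
satisfies $\mathcal E(\psi)\leq C_0$ and $\nu(\psi=1)>3/5$. Also $\{\psi>0\}\subset E\cap\{u<1+6\eps\}$.

Let $U_i$ be the components of $\{\psi>0\}$, put $m_i=\nu(U_i\cap\{\psi=1\})$, and suppose that no $U_i$ is heavy. If some $m_i\geq1/5$, then $\psi\mathbf 1_{U_i}$ contradicts \eqref{H}. Otherwise there is a finite set of indices $I$ with $1/5\leq\sum_Im_i<2/5$, and $\sum_I\psi\mathbf 1_{U_i}$ contradicts \eqref{H}. So some $U_i$ is heavy.

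\emph{Step 4: conclusion.} For $u$ as in Step 3, Step 2 gives a heavy plate $E'\subset U_u$. By \eqref{extremal} and Lemma \ref{cage},
\begin{equation}\label{close}
\norm{\nabla(u\wedge1-w)}_3\leq\omega(6\eps)\leq\sigma^2/2 .
\end{equation}
Apply Step 2 to $\{w_0>t_0\}$ to obtain a plate $P$ with potential $u$. Apply it again to $U_u$ to obtain a plate $P'$ with potential $v$. Both $u$ and $v$ satisfy \eqref{close}, and $u\leq1+\sigma$ on $P'$. This contradicts Lemma \ref{branch}.
\end{proof}

To apply Theorem \ref{sep} we close up the Jang graph. The point is that the weighted area $\rho\,dA$ remains controlled through both the Jang deformation and the conformal change that follows it. In the notation of Proposition \ref{jang}, put $G_\ell=G\setminus\bigcup_i\Sigma_i\times(2\ell,\infty)$.

\begin{lem}\label{closing}
Let $\Omega$ be admissible with $\rho>0$. Then each $\Sigma_i$ is a sphere with $\int_{\Sigma_i}\rho\,dA\leq1/2$. Given $\theta\in(0,1)$, for all large $\ell$ the manifold $G_\ell$ is contained in a closed simply connected manifold $N$ with a metric $g'$ of positive scalar curvature $R'$, such that on $G_\ell$
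\begin{equation}\label{compare}
R'\,dA_{g'}\geq16\pi\theta\rho\,dA_g,\qquad|d\psi|_{g'}^3\,dV_{g'}\geq\theta\,|d\psi|_{\bar g}^3\,dV_{\bar g}
\end{equation}
for all tangent $2$-planes and all Lipschitz functions $\psi$.
\end{lem}

\begin{proof}
Apply \eqref{form} to the product of a function $\phi$ on $\Sigma_i$ and a slowly varying cutoff in $t$ supported far along the end. In the limit we get
\begin{equation}\label{stable}
\int_{\Sigma_i}\big(|\nabla\phi|^2+K\phi^2\big)\,dA\geq8\pi\int_{\Sigma_i}\rho\phi^2\,dA .
\end{equation}
The choice $\phi=1$ gives the first assertion.

Write $\gamma_i=e^{2h}\gamma_*$ with $\gamma_*$ round, and put $\gamma(s)=e^{2(1-s)h}\gamma_*$ for $s\in[0,1]$. As in \cite{MS}, the left side of \eqref{stable}, computed for $\gamma(s)$, is affine in $s$. It is therefore uniformly positive definite.

We modify each end as follows. On $[2\ell,2\ell+1]$, interpolate from $\bar g$ to $dt^2+\gamma_i$. On $[2\ell+1,6\ell]$, use $dt^2+\gamma(s(t/\ell))$, where $s$ is a fixed smooth function into $[0,1]$ equal to $0$ on $(-\infty,4]$ and to $1$ on $[5,\infty)$. There the scalar curvature is $2K+O(\ell^{-2})$. At $t=6\ell$, attach a fixed cap of positive scalar curvature. The resulting compact manifold $\hat G$ is $\Omega$ with each $D_i$ replaced by a ball. By van Kampen's theorem, $\hat G$ and its double $N$ are simply connected.

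Fix $\theta'\in(\theta,1)$. Let $W$ be $16\pi\theta'\rho$ times a cutoff that equals $1$ on $G_\ell$ and $0$ for $t\geq2\ell+1$. On $\hat G$ consider
\[
\mathcal Q(\phi)=\int\big(8|\nabla\phi|^2+(R-W)\phi^2\big)+2\int_{\partial\Omega}\bar H\phi^2 .
\]
For large $\ell$ we have $\mathcal Q(\phi)\geq c\norm\phi_2^2$, with $c>0$ independent of $\ell$, in two cases. If $\phi$ vanishes beyond $t=4\ell$, this follows from \eqref{form}, because $\rho>0$ and the metric is $C^2$-close to $\bar g$. If $\phi$ is supported beyond $t=3\ell$, it follows by integrating over cross-sections and using $R>0$ on the caps. Choose a partition $\chi_1^2+\chi_2^2=1$ adapted to these two regions, with $|\nabla\chi_j|\leq C/\ell$. Then every $\phi$ satisfies
\[
\mathcal Q(\phi)=\sum_j\Big(\mathcal Q(\chi_j\phi)-8\int|\nabla\chi_j|^2\phi^2\Big)\geq\frac c2\norm\phi_2^2 .
\]
Thus, for fixed large $\ell$, the form $\mathcal Q$ is coercive on $W^{1,2}(\hat G)$.

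Near $\partial\Omega$ write $\bar g=dx^2+q_x$, where $x$ is the distance to the boundary. Let $b_\delta$ be the convolution of $|x|$ with a standard even mollifier supported in $[-\delta,\delta]$. Using $dx^2+q_{b_\delta(x)}$ near $\partial\Omega$ defines a smooth metric $g_\delta$ on $N$. It is within $O(\delta)$ of the doubled metric, and equals it for $|x|\geq\delta$. For $|x|<\delta$, its scalar curvature is $2b_\delta''\bar H+O(1)$, where $b_\delta''\geq0$ and $\int b_\delta''\,dx=2$.

Extend $W$ evenly to $N$, and let $\phi_\pm$ be the restrictions of $\phi$ to the two halves. The traces of $\phi$ on the slices $\{x=\text{const}\}$ are $\frac12$-H\"older in $x$ with values in $L^2$. It follows that
\[
\int_N\big(8|\nabla\phi|^2+(R_{g_\delta}-W)\phi^2\big)dV_{g_\delta}=\mathcal Q(\phi_+)+\mathcal Q(\phi_-)+O(\sqrt\delta)\norm\phi_{W^{1,2}}^2 .
\]
So for small $\delta$, the operator $-8\Delta+R_{g_\delta}-W$ is positive. It remains positive when $W$ is replaced by a slightly larger smooth function. Let $\phi>0$ be the resulting first eigenfunction, and put $g'=\phi^4g_\delta$. Then $R'\phi^4>W\geq0$, so $R'\,dA_{g'}\geq W\,dA_{g_\delta}$. On $G_\ell$ we have $g_\delta\to\bar g$ uniformly and $\bar g\geq g$. Since $|d\psi|^3dV$ is conformally invariant, both inequalities in \eqref{compare} hold for small $\delta$.
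\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa=L(B)/M(B)$ and $d\nu=\mathbf 1_B\rho\,dV/M(B)$. We use only that $\nu$ is an absolutely continuous probability measure with
\begin{equation}\label{cheeger}
\min\{\nu(\Omega_1),\nu(\Omega_2)\}\leq\kappa\int_S\rho\,dA\qquad\text{for every cut }S.
\end{equation}
Let $a=25\max\{C_0,1\}$. We show that if $\kappa\leq1/a$, then some spherical apparent horizon encloses a region $D$ with $\nu(\Omega\setminus D)\leq\kappa/2$.

Write $\mathcal V(\phi,\nu)=\iint|\phi(x)-\phi(y)|\,d\nu(x)\,d\nu(y)$. For smooth $\phi$, inequality \eqref{cheeger} and the coarea formula give
\begin{equation}\label{poincare}
\mathcal V(\phi,\nu)=2\int_\R\nu(\phi>s)\,\nu(\phi\leq s)\,ds\leq2\kappa\int_\Omega\rho\,|\nabla\phi| .
\end{equation}
Since $\rho$ is continuous, this extends by smooth approximation to bounded functions of bounded variation.

\emph{Suppose first that $\rho>0$.} Take $N$ from Lemma \ref{closing} with $\theta=1/2$. In what follows, $o(1)$ refers to $\ell\to\infty$. Put
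\[
D_i(t)=D_i\cup\big(\Sigma_i\times[t,\infty)\big)\subset\Omega,\qquad Z_i=\Sigma_i\times[\ell,2\ell],\qquad m_i=\nu(D_i(\ell)).
\]
Then $m_i=\nu(D_i)+o(1)$. Define a probability measure $\nu'$ on $G_\ell\subset N$ by keeping $\nu$ outside $\bigcup D_i(\ell)$ and placing the mass $m_i$ on $Z_i$ as a multiple of the product measure. Let $\psi$ be given by Theorem \ref{sep} for $(N,g',\nu')$. Then $\mathcal V(\psi,\nu')\geq2/25$.

Applying the first inequality in \eqref{compare} to the planes $\ker d\psi$ gives
\[
\int_{G_\ell}\rho\,|d\psi|_g\,dV_g\leq\frac{C_0}{8\pi}.
\]
The second inequality bounds $\int_{Z_i}|d\psi|^3_{\bar g}\,dV_{\bar g}$ by $2C_0$. Let $c_i(t)$ be the mean of $\psi(\cdot,t)$ over $(\Sigma_i,\gamma_i)$. The Poincar\'e inequality on $\Sigma_i$ and H\"older's inequality give
\begin{equation}\label{mean}
\frac1\ell\int_\ell^{2\ell}\!\!\int_{\Sigma_i}|\psi-c_i(t)|\,dA\,dt=O(\ell^{-1/3}).
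\end{equation}
Let $\tilde\psi$ equal $c_i(t)$ on $Z_i$ and $\psi$ elsewhere. By \eqref{mean}, $\mathcal V(\tilde\psi,\nu')\geq2/25-o(1)$.

We now transfer $\psi$ to $\Omega$. Choose $t_i\in[\ell,2\ell]$ independently and uniformly at random. Let $\phi$ equal the constant $c_i(t_i)$ on $D_i(t_i)$, and equal $\psi$ on the rest of $\Omega$. By \eqref{mean}, the jumps of $\phi$ have expected total size $o(1)$, so
\[
\mathbb E\int_\Omega\rho\,|\nabla\phi|\leq\frac{C_0}{8\pi}+o(1).
\]
Resetting $\phi$ to $c_i(t_i)$ on all of $D_i(\ell)$ changes $\mathcal V(\phi,\nu)$ by $o(1)$. After this change, the expectation of $\mathcal V(\phi,\nu)$ is exactly $\mathcal V(\tilde\psi,\nu')$ minus the contribution of pairs of points lying in the same $Z_i$. That contribution is at most $\sum m_i^2$. Taking expectations in \eqref{poincare} and letting $\ell\to\infty$, we obtain
\[
\sum_i\nu(D_i)^2\geq\frac2{25}-\frac{\kappa C_0}{4\pi}\geq\frac1{25}.
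\]
So the family of horizons is nonempty, and some $i$ has $\nu(D_i)\geq1/25$. Apply \eqref{cheeger} to the cut $\Sigma_i$ and use Lemma \ref{closing}:
\[
\min\{\nu(D_i),\nu(\Omega\setminus D_i)\}\leq\frac\kappa2<\frac1{25}.
\]
Hence $\nu(\Omega\setminus D_i)\leq\kappa/2$.

\emph{Now let $\rho\geq0$.} Since $\partial\Omega\neq\emptyset$, there is a smooth function $x$ on $\Omega$ without critical points. For large $\lambda$, the function $h=-e^{\lambda x}$ satisfies $-\Delta h>|k||\nabla h|$. Put $g_j=e^{2h/j}g$ and $k_j=e^{h/j}k$. The conformal transformation laws give
\[
8\pi e^{2h/j}\rho_j\geq8\pi\rho+\frac2j\big(-\Delta h-|k||\nabla h|\big)-\frac{|\nabla h|^2}{j^2}.
\]
So for large $j$ the data $(g_j,k_j)$ are admissible, and
\begin{equation}\label{strict}
\rho_j>0,\qquad\rho_j\,dA_{g_j}\geq\rho\,dA_g .
\end{equation}
Thus \eqref{cheeger} holds for $(g_j,k_j)$ with the same $\nu$ and $\kappa$. The first case gives spherical horizons enclosing regions $D^j$ with $\nu(\Omega\setminus D^j)\leq\kappa/2$. By Proposition \ref{jang}(iii), a subsequence converges to a spherical apparent horizon of $(g,k)$. The enclosed regions converge in volume, so the inequality passes to the limit.
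\end{proof}

\begin{proof}[Proof of Corollary \ref{hoop}]
Let $d=\diam B_0$. By the isoperimetric inequality for log-concave measures \cite{LS}, if a surface $S_0$ divides $B_0$, then one side has $\rho_0$-measure at most $d\int_{S_0}\rho_0\,dA$. Under $\Phi$, weighted volumes change by a factor of at most $\Lambda^4$, and weighted areas by a factor of at most $\Lambda^3$. So $L(B)\leq\Lambda^7d$. Thin convex curves along a diameter show that $\mathcal C(B)\geq2d/\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{explicit}]
We use Llarull's theorem \cite{Ll} in its scale-invariant form (cf.\ Listing \cite{Lis}): if $N$ is a closed oriented Riemannian $3$-manifold and a smooth map $f:N\to S^3$ satisfies $R>6|\Lambda^2df|$ everywhere, then $\deg f=0$. Here $|\Lambda^2df|$ is the largest factor by which $f$ stretches area. Llarull's proof applies the Lichnerowicz formula on the product of $N$ with a long circle, and it uses only this pointwise inequality.

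Suppose that $\Omega$ has no apparent horizon. By Proposition \ref{jang}(iii), the Jang graph of the data $(g_j,k_j)$ above has no ends when $j$ is large. For any $\theta<1$, Lemma \ref{closing} and \eqref{strict} then give a closed manifold $N\supset\Omega$ with $R'>0$, such that $R'\,dA_{g'}\geq16\pi\theta\rho\,dA_g$ on $\Omega$.

The map
\[
x\mapsto\big(1-2|x|^2,\ 2\sqrt{1-|x|^2}\;x\big)
\]
sends the open unit ball diffeomorphically onto $S^3$ minus a point. Its radial stretch is $2(1-|x|^2)^{-1/2}$ and its tangential stretch is $2(1-|x|^2)^{1/2}$, so it stretches area by at most $4$. Compose it with a smooth degree one map of $S^3$ that collapses a small neighbourhood of the missing point and has Lipschitz constant close to $1$. For any $\eta>0$ we obtain in this way a map $f_0$ that is constant near the boundary and has $|\Lambda^2df_0|\leq4(1+\eta)$.

The map $\Phi^{-1}$ has Jacobian $4\pi\rho/(3M(B))$ and singular values at least $1/r$. It therefore stretches area by at most $4\pi\rho r/(3M(B))$. Extend $f=f_0\circ\Phi^{-1}$ to $N$ by a constant. Then $\deg f=\pm1$, and on $B$
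\[
6|\Lambda^2df|_g\leq16\pi\rho\,(1+\eta)\frac{2r}{M(B)}.
\]
Choose $\eta$ and $\theta$ with $2r(1+\eta)/M(B)<\theta<1$. Then $6|\Lambda^2df|_{g'}<R'$ on all of $N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
(i) Take coordinates $(x,z)\in\R^2\times\R$ with the $z$-axis along a diameter of $B_0$. Let $U$ be the projection of $B_0$ to $\R^2$, and put $\rho_0=m/|B_0|$. Steiner symmetrization gives $|B_0|\geq\frac13|U|\diam B_0$, so $\rho_0|U|\leq3\cdot10^{-3}$.

Let $U'$ be the dilate of $U$ by a factor $2$ about an interior point, and let $d=\diam U'$. Choose $q\in C_c^\infty(U')$ with $0\leq q\leq\rho_0$ and $q=\rho_0$ on $U$. Set
\[
h(x)=4\int q(y)\log\frac d{|x-y|}\,dy,\qquad g=e^{2h}|dx|^2+dz^2,\qquad k=0 .
\]
Then $\rho=qe^{-2h}\geq0$ and $M(B_0)=m$. The width of $U'$ perpendicular to a diameter is at most $2|U'|/d$. Hence $0\leq h\leq16\rho_0|U'|<1/5$ on $U$, and $B_0$ is a $2$-convex body.

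On a level set of $F=|x|^2+z^2$, let $n'$ be the horizontal part of the unit normal, and let $|dh|$ denote the Euclidean norm. Computing the Hessian of $F$ gives
\[
|\nabla F|H\geq e^{-2h}\Big(4-2\big(1+|x||dh|\big)|n'|_g^2\Big).
\]
As $|x|\to\infty$ we have $|x||dh|\to4\int q<1$. On bounded sets of $x$ we have $n'\to0$ as $F\to\infty$. So a large sublevel set of $F$ is admissible. It contains no closed minimal surface, because $z$ would be harmonic, and hence constant, on such a surface.

(ii) Let $\gamma=dr^2+\phi(r)^2d\vartheta^2$ be a smooth non-flat metric on $\R^2$ with $\phi'>0$ and $\phi''\leq0$, and with $\phi''=0$ for $r\geq1$. The spacetime $-dt^2+\gamma+dz^2$ has Einstein tensor $K_\gamma(dt^2-dz^2)$, so it satisfies the dominant energy condition.

Fix a cutoff $0\leq\chi\leq1$ on $\R^2$, supported in $\{1<r<3\}$, with $\chi(x_0)=1$ at some point $x_0$. Given $n$, choose an oscillating function $f\in C_c^\infty(\R)$ with
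\[
\sup|f'|<1,\qquad\int_0^n\sqrt{1-f'^2}\,dz\leq1 .
\]
By increasing the frequency we can make $\sup|f|$ so small that the slice $t=\chi(x)f(z)$ is spacelike. In this slice let $B=\{r<3\}\times(0,n)$. Then $M(B)$ is a fixed positive multiple of $n$. The segment $\{x_0\}\times(0,n)$ has length at most $1$, and every point of $B$ is within intrinsic distance $6$ of it. So $B$ has diameter at most $13$.

Put $\varrho=\sqrt{r^2+z^2}$. A large sublevel set $\Omega$ of $\varrho$ in the slice is admissible, since $t=0$ near its boundary and $\Delta\varrho=(1+r\phi'/\phi)/\varrho>0$ in the metric $\gamma+dz^2$. The functions $\varrho\mp t$ have null gradients where $\varrho>0$. They therefore have no critical points on the slice except at $\varrho=0$, which is a strict local minimum.

Let $\Sigma\subset\Omega$ enclose a region $D$. The maximum of $\varrho\mp t$ on $D$ is then attained on $\Sigma$, at a point where its gradient is an outward null normal, future or past directed respectively. By the second derivative test, the corresponding null expansion of $\Sigma$ at that point is at least $\Delta\varrho>0$. So $\Sigma$ is not an apparent horizon.
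\end{proof}

\begin{thebibliography}{99}

\bibitem{AMMO} V. Agostiniani, C. Mantegazza, L. Mazzieri and F. Oronzio, \emph{Riemannian Penrose inequality via nonlinear potential theory}, arXiv:2205.11642.

\bibitem{ALY} A. Alaee, M. Lesourd and S.-T. Yau, \emph{A localized spacetime Penrose inequality and horizon detection with quasi-local mass}, J. Differential Geom. \textbf{125} (2023).

\bibitem{ABKK} B. Allen, E. Bryden, D. Kazaras and M. Khuri, \emph{Proof of the spacetime Penrose inequality with suboptimal constant in the asymptotically flat and asymptotically hyperboloidal regimes}, arXiv:2504.10641.

\bibitem{AEM} L. Andersson, M. Eichmair and J. Metzger, \emph{Jang's equation and its applications to marginally trapped surfaces}, Contemp. Math. \textbf{554} (2011).

\bibitem{BMO} P. Bizo\'n, E. Malec and N. \'O Murchadha, \emph{Trapped surfaces in spherical stars}, Phys. Rev. Lett. \textbf{61} (1988).

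\bibitem{Bray} H. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001).

\bibitem{CD} B. Colbois and J. Dodziuk, \emph{Riemannian metrics with large $\lambda_1$}, Proc. Amer. Math. Soc. \textbf{122} (1994).

\bibitem{Ei} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. \textbf{83} (2009).

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris \textbf{270} (1970).

\bibitem{HKKZ} S. Hirsch, D. Kazaras, M. Khuri and Y. Zhang, \emph{Spectral torical band inequalities and generalizations of the Schoen--Yau black hole existence theorem}, arXiv:2301.08270.

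\bibitem{HMT} S. Hirsch, P. Miao and L.-F. Tam, \emph{Monotone quantities of $p$-harmonic functions and their applications}, arXiv:2211.06939.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{Kh} M. Khuri, \emph{The hoop conjecture in spherically symmetric spacetimes}, Phys. Rev. D \textbf{80} (2009), arXiv:0912.3533.

\bibitem{KX} M. Khuri and N. Xie, \emph{Inequalities between size, mass, angular momentum, and charge for axisymmetric bodies and the formation of trapped surfaces}, Ann. Henri Poincar\'e \textbf{18} (2017), arXiv:1610.04892.

\bibitem{Lin} P. Lindqvist, \emph{On the equation $\Div(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$}, Proc. Amer. Math. Soc. \textbf{109} (1990).

\bibitem{LM} Y. Liokumovich and D. Maximo, \emph{Waist inequality for 3-manifolds with positive scalar curvature}, arXiv:2012.12478.

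\bibitem{Lis} M. Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.

\bibitem{LY} C.-C. M. Liu and S.-T. Yau, \emph{Positivity of quasi-local mass II}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem{Ll} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998).

\bibitem{LS} L. Lov\'asz and M. Simonovits, \emph{Random walks in a convex body and an improved volume algorithm}, Random Structures Algorithms \textbf{4} (1993).

\bibitem{Ma} E. Malec, \emph{Hoop conjecture and trapped surfaces in nonspherical massive systems}, Phys. Rev. Lett. \textbf{67} (1991).

\bibitem{MX} E. Malec and N. Xie, \emph{Brown--York mass and the hoop conjecture in non-spherical massive systems}, arXiv:1503.01354.

\bibitem{MS} C. Mantoulidis and R. Schoen, \emph{On the Bartnik mass of apparent horizons}, Classical Quantum Gravity \textbf{32} (2015).

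\bibitem{MY} L. Mazurowski and X. Yao, \emph{Mass, conformal capacity, and the volumetric Penrose inequality}, arXiv:2410.09626.

\bibitem{Mi} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002).

\bibitem{Mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. \textbf{14} (1961).

\bibitem{OA} OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint (2026), github.com/openai/math.

\bibitem{SY2} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem II}, Comm. Math. Phys. \textbf{79} (1981).

\bibitem{SY3} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem{Se} H.-J. Seifert, \emph{Naked singularities and cosmic censorship: comment on the current situation}, Gen. Relativity Gravitation \textbf{10} (1979).

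\bibitem{ST} Y. Shi and L.-F. Tam, \emph{Quasi-local mass and the existence of horizons}, Comm. Math. Phys. \textbf{274} (2007).

\bibitem{St} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022).

\bibitem{Th} K. Thorne, \emph{Nonspherical gravitational collapse: a short review}, in \emph{Magic without Magic: John Archibald Wheeler}, Freeman, 1972.

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984).

\bibitem{Y} S.-T. Yau, \emph{Geometry of three manifolds and existence of black hole due to boundary effect}, Adv. Theor. Math. Phys. \textbf{5} (2001).

\end{thebibliography}

\end{document}
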